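\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,latexsym,amsmath,amsfonts}

\numberwithin{equation}{section}
\def\bigO{{\cal O}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Assumptions}[theorem]{Assumptions}
\newtheorem{Remark}[theorem]{Remark}
\newenvironment{remark}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{proof}%
{\rm \trivlist \item[\hskip \labelsep{\bf Proof. }]}%
{\hspace*{\fill}$\Box$\endtrivlist}

\begin{document}
\title{The break-up profile for the KdV equation in the small dispersion limit using energy estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of a theorem of Claeys and Grava: near a generic point of gradient catastrophe of the Hopf equation, the solution of
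\[
u_t+6uu_x+\e^2u_{xxx}=0,\qquad u(x,0,\e)=u_0(x),
\]
is described, up to an error $\bigO(\e^{4/7})$, by the real pole-free solution of the second member of the Painlev\'e I hierarchy. The proof rests on one weighted energy inequality. It uses no scattering theory, WKB analysis or Riemann-Hilbert problem. It applies to smooth initial data which need not be analytic, and it produces the pole-free solution along the way.
\end{abstract}

\section{Introduction}

If the initial data decrease somewhere, the solution of the Hopf equation
\begin{equation}\label{hopf}
u_t+6uu_x=0,\qquad u(x,0)=u_0(x),
\end{equation}
develops an infinite slope at a finite time $t_c$. The solution of the Korteweg-de Vries (KdV) equation
\begin{equation}\label{KdV}
u_t+6uu_x+\e^2u_{xxx}=0,\qquad u(x,0,\e)=u_0(x),
\end{equation}
stays smooth instead. For small $\e$ it follows the Hopf solution while $t<t_c$, and afterwards it oscillates rapidly in a region which opens at the point of gradient catastrophe $(x_c,t_c)$, see \cite{GP,LL,DVZ}.

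Gurevich and Pitaevskii \cite{GP} argued that the onset of the oscillations is governed by a special solution of
\begin{equation}\label{KdVU}
U_T+UU_X+\tfrac1{12}U_{XXX}=0
\end{equation}
which grows like a cube root. Suleimanov \cite{S} found that this solution also obeys the second member $P_I^2$ of the Painlev\'e I hierarchy,
\begin{equation}\label{PI2}
X=TU-G[U],\qquad G[U]=\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}.
\end{equation}
Its behavior for fixed $T$ is
\begin{equation}\label{asym}
U(X,T)=\mp(6|X|)^{1/3}\mp\tfrac13\,6^{2/3}\,T|X|^{-1/3}+\bigO(|X|^{-1}),\qquad X\to\pm\infty.
\end{equation}
Dubrovin \cite{D} conjectured that the same function describes the break-up for generic Hamiltonian perturbations of (\ref{hopf}). The existence of a real solution of (\ref{KdVU})--(\ref{asym}) without real poles was proved by Claeys and Vanlessen \cite{CV}, and its uniqueness goes back to Moore \cite{Moore}.

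Claeys and Grava \cite{CG} proved the conjecture for the KdV equation with analytic single-hump data. They combine the inverse scattering transform, exact WKB asymptotics for the reflection coefficient, a steepest descent analysis of a Riemann-Hilbert problem, and a local parametrix built from the Riemann-Hilbert problem for $P_I^2$. The extensions in \cite{CG2,C} take the same route, and we know of no other proof.

\medskip

Our aim is to show that energy estimates suffice. The reason is simple. In the variables of (\ref{KdVU}), the slope of the Hopf solution is at least $-1/|T|$ for $T<0$, so an error committed at time $T$ is amplified in $L^2$ by a factor of order at most $|T|^{1/2}$. The error committed by neglecting dispersion is of order $|T|^{-13/4}$, and the product is integrable. The rescaled KdV solutions therefore stay bounded and have a limit $U$. The same inequality, applied to the residual of (\ref{PI2}), shows that $U$ solves $P_I^2$. Applied once more, it gives the rate of convergence.

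\medskip

Several ingredients are borrowed. Closest in method is the work of Chaturvedi and Graham \cite{ChG} on the viscous Burgers equation up to the time of shock formation; see also Il'in \cite{Ilin}. The weight $|T|^{1/2}+|X|^{1/3}$, the view of the inner profile as an ancient solution, and the use of energy estimates to justify the matching all appear in \cite{ChG}. There the inner problem is controlled by the comparison principle, which KdV lacks. Energy estimates for (\ref{KdV}) at fixed times before $t_c$ are in \cite{MR}, and weighted estimates around the self-similar Hopf solution are familiar from blow-up theory, see e.g.\ \cite{OP}. Solutions with prescribed behavior at infinite time are obtained by compactness in, e.g., \cite{Martel}. The link between (\ref{PI2}) and a symmetry of KdV is due to Suleimanov \cite{S}, and it underlies the string equations of \cite{D,MR2}.

\subsection{Statement of result}

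\begin{Assumptions}\label{assumptions}\
\begin{itemize}
\item[(a)] $u_0$ is real and belongs to $H^\infty=\bigcap_nH^n(\mathbb R)$.
\item[(b)] $u_0'$ attains its minimum at a point $\xi_c$ where $u_0'(\xi_c)<0$ and $u_0'''(\xi_c)\neq0$.
\end{itemize}
\end{Assumptions}
By (a), equation (\ref{KdV}) has a unique global solution, which is smooth in $t$ with values in $H^\infty$ \cite{BS}. The characteristics of (\ref{hopf}) are the lines $x=\xi+6tu_0(\xi)$, and the catastrophe occurs at
\[
t_c=-\frac1{6u_0'(\xi_c)},\qquad u_c=u_0(\xi_c),\qquad x_c=\xi_c+6t_cu_c.
\]
If $f_-$ denotes the inverse of $u_0$ near $\xi_c$, then
\begin{equation}\label{k}
f_-'(u_c)=-6t_c,\qquad f_-''(u_c)=0,\qquad k:=-f_-'''(u_c)=\frac{u_0'''(\xi_c)}{u_0'(\xi_c)^4}>0.
\end{equation}

\begin{theorem}\label{main}
Let $u_0$ satisfy Assumptions \ref{assumptions}, and let $U$ be the real pole-free solution of the $P_I^2$ equation (\ref{PI2}) with asymptotics (\ref{asym}). As $\e\to0$, the solution of (\ref{KdV}) satisfies
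\begin{equation}\label{expansion}
u(x,t,\e)=u_c+\left(\frac{2\e^2}{k^2}\right)^{1/7}
U\left(\frac{x-x_c-6u_c(t-t_c)}{(8k\e^6)^{1/7}},\frac{6(t-t_c)}{(4k^3\e^4)^{1/7}}\right)+\bigO(\e^{4/7}),
\end{equation}
uniformly as long as the two arguments of $U$ remain bounded. In particular, (\ref{expansion}) holds in every double scaling limit in which these arguments converge.
\end{theorem}

\begin{remark}
This contains \cite[Theorem 1.2]{CG}. There $u_0$ is a decaying negative hump, analytic in the union $\mathcal S$ of a strip and a double sector around the real axis, and the genericity condition $f_-'''(u_c)\ne0$ is our (b). We understand the decay of $u_0$ to hold throughout $\mathcal S$. The preprint version of \cite{CG} leaves this tacit, but the WKB theory \cite{Ramond} invoked there presupposes it, and Claeys and Grava write it out as $u_0(x)=\bigO(|x|^{-3-s})$ in $\mathcal S$, $s>0$, when they restate their hypotheses in \cite[Assumptions 1.1]{CG2}. Cauchy's estimates then give (a). We need neither analyticity, nor a sign, nor a single hump.
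\end{remark}

\begin{remark}
We do not assume that $U$ exists. We construct a real smooth solution of (\ref{KdVU})--(\ref{asym}) on $\mathbb R^2$ for which (\ref{expansion}) holds. Uniqueness serves only to identify it with the function in \cite{CV,CG}, and the following known case is enough: for $T=0$, equation (\ref{PI2}) has only one real smooth solution satisfying (\ref{asym}) \cite{Moore,Kapaev}. Indeed, after (\ref{PI2}) is used to eliminate derivatives of order four and higher, (\ref{KdVU}) becomes, for each $X$, a polynomial system of ODEs in $T$ for $(U,U_X,U_{XX},U_{XXX})$. Two solutions which agree at $T=0$ thus agree everywhere.

Apart from this and from \cite{BS}, we quote only the Gagliardo-Nirenberg inequalities and the classical conservation laws of KdV.
\end{remark}

\subsection{Outline for the rest of the paper}
Section \ref{sec:hopf} turns the Hopf solution into an approximate solution of KdV. Section \ref{sec:energy} contains the energy inequality and the uniform bounds that follow from it. In Section \ref{sec:proof} we prove Theorem \ref{main}. In these three sections we suppose that $\xi_c$ is the only minimum point of $u_0'$, so that there is a single point of gradient catastrophe at time $t_c$. Section \ref{sec:several} is needed only in the exceptional case where there are others.

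\section{The Hopf solution near the gradient catastrophe}\label{sec:hopf}

\subsection{Rescaling and norms}
Put
\[
\delta=\left(\frac{2\e^2}{k^2}\right)^{1/7},\qquad X=\frac{x-x_c-6u_c(t-t_c)}{k\delta^3},\qquad T=\frac{6(t-t_c)}{k\delta^2},
\]
and write $u=u_c+\delta V^\delta(X,T)$. Then $X$ and $T$ are the arguments of $U$ in (\ref{expansion}), and $V^\delta$ solves (\ref{KdVU}) for $T\ge T_\delta:=-6t_c/(k\delta^2)$. We have to show that $V^\delta-U=\bigO(\delta)$ on compact sets.

Write the Hopf solution in the same way as $u_c+\delta v^\delta(X,T)$. On the characteristics issuing from a neighborhood of $\xi_c$ we have $x=6tu+f_-(u)$. By (\ref{k}) this means that $v=v^\delta$ solves
\begin{equation}\label{cubic}
X=Tv-\tfrac16v^3+\delta v^4g(\delta v),
\end{equation}
with $g$ smooth near $0$. For $\delta=0$ we define $v^0$ by this equation, and we set $T_0=-\infty$.

Fix $M\ge0$. We work in the strip $T_\delta\le T\le M$, with $\delta$ small, and use the weights
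\[
\tau=M+1-T,\qquad R=\tau^{1/2}+|X|^{1/3}.
\]
We write $\p=\p_X$, and $\|\cdot\|$ for the norm of $L^2(\mathbb R)$. Constants denoted by $C$ or implied by $\lesssim$ may depend on $u_0$, on $M$ and on the number of derivatives, but not on $\delta$, $X$ or $T$. Note that $\tau\ge1$, that $\delta\lesssim\tau^{-1/2}$, and that
\begin{equation}\label{Rint}
\|R^{-p}\|_{L^2(R\ge\lambda)}\lesssim\lambda^{3/2-p},\qquad\mbox{in particular}\quad\|R^{-p}\|\lesssim\tau^{3/4-p/2},\qquad p>\tfrac32.
\end{equation}
Our estimates are expressed in the time dependent norms
\[
\|z\|_n^2=\sum_{j=0}^n\tau^{2j+1}\|\p^jz\|^2.
\]
From the definition and from $\|z\|_\infty^2\le\|z\|\,\|z_X\|$ we get
\begin{equation}\label{sob}
\|\p z\|_n\le\tau^{-1}\|z\|_{n+1},\qquad\|\p^jz\|_\infty\le\tau^{-j-1}\|z\|_{j+1}.
\end{equation}

\subsection{The approximate solution}

\begin{lemma}\label{lem:hopf}
There are $L,\eta>0$ such that, for small $\delta\ge0$, the function $v^\delta$ is single-valued and smooth where $R\ge L$, and for all $j\ge0$,
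\begin{align}
&|\p^jv^\delta|\lesssim R^{1-3j},\qquad|\p^j(v^\delta-v^0)|\lesssim\delta R^{2-3j},&&\mbox{for $L\le R\le\eta/\delta$,}\label{near}\\
&|\p^jv^\delta|\lesssim\delta^{3j-1},\qquad\|\p^{j+1}v^\delta\|_{L^2(R\ge\eta/\delta)}\lesssim\delta^{3j+1/2},&&\mbox{for $R\ge\eta/\delta$.}\label{far}
\end{align}
\end{lemma}
\begin{proof}
The Jacobian of the characteristic map is
\[
J=1+6tu_0'(\xi)=\Big(1-\frac t{t_c}\Big)+\frac t{t_c}J_c(\xi),\qquad J_c=1+6t_cu_0'\gtrsim\min\{(\xi-\xi_c)^2,1\}.
\]
It is therefore positive unless $0\le T\le M$ and $|\xi-\xi_c|\lesssim\delta$. By (\ref{cubic}), these exceptional values correspond to a bounded set of points $(X,T)$. So if $L$ is large, exactly one characteristic passes through each point with $R\ge L$.

The region $R\ge\eta/\delta$ lies at a fixed distance from $(x_c,t_c)$, so that $J\gtrsim1$ there. In this region every $x$-derivative of the Hopf solution is bounded both in $L^\infty$ and in $L^2$. After rescaling, this is (\ref{far}).

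On the compact arc $\Gamma=\{|X|^{1/3}+|T|^{1/2}=1,\ T\le0\}$, the cubic (\ref{cubic}) with $\delta=0$ has a single real root, and this root is simple. By the implicit function theorem it continues to a smooth root $\Phi(X,T,\delta)$ of (\ref{cubic}) on a neighborhood of $\Gamma\times\{0\}$. Now take a point at which $R$ has the value $r\in[L,\eta/\delta]$. Then $(X/r^3,T/r^2)$ lies within $(M+1)/L^2$ of $\Gamma$. If $L$ is large and $\eta$ is small, the scale invariance of (\ref{cubic}) gives
\[
v^\delta(X,T)=r\,\Phi(X/r^3,T/r^2,\delta r)
\]
near this point. Differentiating with $r$ fixed, we obtain (\ref{near}).
\end{proof}

We now simply cut out the singularity. Let $\theta(X,T)$ be smooth, equal to $0$ near the set $R\le L$ and equal to $1$ for $R\ge2L$. The approximate solution $b=b^\delta$ and its residual $\rho=\rho^\delta$ are
\[
b=\theta v^\delta,\qquad\rho=b_T+bb_X+\tfrac1{12}b_{XXX}.
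\]

\begin{lemma}\label{lem:b}
For small $\delta\ge0$, all $j\ge1$ and all $n\ge0$,
\begin{align}
&b_X\ge-\tau^{-1}-C\tau^{-2},\qquad|\p^jb|\lesssim\tau^{1/2-3j/2},\qquad|\p^j(b^2)|\lesssim\tau^{1-3j/2},\label{b1}\\
&\|\rho\|_n\lesssim\tau^{-11/4},\qquad\|b^2\rho\|_n\lesssim\tau^{-7/4},\label{b2}\\
&|\p^n(b^\delta-b^0)|\lesssim\delta R^2\tau^{-n},\qquad\|\rho^\delta-\rho^0\|_n\lesssim\delta\tau^{-9/4}.\label{b3}
\end{align}
\end{lemma}
\begin{proof}
On the compact set $R\le2L$ everything follows from (\ref{near}) and $v_T=-vv_X$. Elsewhere $b=v^\delta$ and $\rho=\frac1{12}v^\delta_{XXX}$. For $t<t_c$ the slope $u_0'/J$ of the Hopf solution is at least $-1/(6(t_c-t))$. This says that $v^\delta_X\ge-1/|T|$ for $T<0$, and the same is clear for $v^0$. The first inequality in (\ref{b1}) follows for $T\le-1$, and for $T\ge-1$ it only requires $b_X$ to be bounded.

The other pointwise bounds follow from Lemma \ref{lem:hopf}, since $R\ge\tau^{1/2}$ and $\delta\lesssim\tau^{-1/2}$. For $R\ge\eta/\delta$ one estimates $v^\delta$ and $v^0$ separately, noting that $v^0$ obeys (\ref{near}) for all $R\ge L$.

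Finally, consider the $j$-th derivatives, $j\ge0$, of $\rho$, $b^2\rho$ and $\rho^\delta-\rho^0$. For $R\le\eta/\delta$ they are $\bigO(R^{-8-3j})$, $\bigO(R^{-6-3j})$ and $\bigO(\delta R^{-7-3j})$. On $R\ge\eta/\delta$ their $L^2$ norms are $\bigO(\delta^{13/2+3j})$, $\bigO(\delta^{9/2+3j})$ and $\bigO(\delta^{13/2+3j})$. By (\ref{Rint}) and $\delta\lesssim\tau^{-1/2}$, their norms in $L^2(\mathbb R)$ are thus of order at most $\tau^{-13/4-3j/2}$, $\tau^{-9/4-3j/2}$ and $\delta\tau^{-11/4-3j/2}$. It remains to multiply by $\tau^{j+1/2}$.
\end{proof}

\section{Energy estimates}\label{sec:energy}

\subsection{The basic inequality}
The powers of $\tau$ in $\|\cdot\|_n$ are chosen to cancel the growth caused by a slope $-1/\tau$.

\begin{lemma}\label{lem:energy}
Let $a$ and $z$ be real and smooth on $\mathbb R\times[T_1,T_2]$, $T_2\le M$, with $z$ bounded in every $H^m(\mathbb R)$. Suppose that
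\begin{equation}\label{a}
-\tau^{-1}-K\tau^{-3/2}\le a_X\le K,\qquad|\p^ia|\le K\tau^{-i-1/2}\quad\mbox{for $2\le i\le n+1$,}
\end{equation}
and that, with $\mu=0$ or $\mu=1$,
\begin{equation}\label{lin}
z_T+(az)_X+\mu zz_X+\tfrac1{12}z_{XXX}=F.
\end{equation}
Then, with $C$ depending only on $n$ and $K$,
\[
\|z(T_2)\|_n\le C\exp\left(C\mu\int_{T_1}^{T_2}\|z_X\|_\infty\,dT\right)\left(\|z(T_1)\|_n+\int_{T_1}^{T_2}\|F\|_n\,dT\right).
\]
For $n=0$ the exponential factor can be omitted.
\end{lemma}
\begin{proof}
Write $z_j=\p^jz$. Differentiate (\ref{lin}) $j$ times, multiply by $\tau^{2j+1}z_j$ and integrate. The dispersive term drops out, and since $d\tau/dT=-1$,
\begin{multline*}
\frac12\frac d{dT}\big(\tau^{2j+1}\|z_j\|^2\big)=\tau^{2j+1}\int\Big[-(j+\tfrac12)(a_X+\tau^{-1})z_j\\
-\sum_{i=2}^{j+1}\binom{j+1}i(\p^ia)\,z_{j+1-i}-\mu\,\p^j(zz_X)+\p^jF\Big]z_j\,dX.
\end{multline*}
If $a$ is unbounded, we justify this by inserting a cut-off at $|X|\approx\Lambda$ and letting $\Lambda\to\infty$. The extra terms tend to zero because $a$ grows at most linearly.

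By (\ref{a}), the first two terms in the bracket contribute at most $C\tau^{-3/2}\|z\|_n^2$. For the third we use the standard bound $|\int\p^j(zz_X)z_j\,dX|\lesssim\|z_X\|_\infty\|z_j\|^2$, which follows from one integration by parts and the Gagliardo-Nirenberg inequalities. This term vanishes for $j=0$. Summing over $j\le n$,
\[
\frac d{dT}\|z\|_n\le C\big(\tau^{-3/2}+\mu\|z_X\|_\infty\big)\|z\|_n+\|F\|_n.
\]
Since $\int_{-\infty}^M\tau^{-3/2}dT=2$, Gronwall's inequality gives the result.
\end{proof}

\subsection{Uniform bounds for the KdV solution}
For $\delta>0$, the difference $w=w^\delta=V^\delta-b^\delta$ belongs to $H^\infty$ and satisfies
\begin{equation}\label{w}
w_T+(bw)_X+ww_X+\tfrac1{12}w_{XXX}=-\rho,\qquad w(T_\delta)=0.
\end{equation}

\begin{proposition}\label{prop:w}
For every $n$ we have $\|w\|_n\lesssim\tau^{-7/4}$ and $\|b^2w\|_n\lesssim\tau^{-3/4}$.
\end{proposition}
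\begin{proof}
Put $\Theta(T)=\int_{T_\delta}^T\|w_X\|_\infty\,dT'$. By (\ref{b1}), $a=b$ satisfies (\ref{a}), so that Lemma \ref{lem:energy} and (\ref{b2}) give
\begin{equation}\label{boot}
\|w\|_0\lesssim\tau^{-7/4},\qquad\|w\|_n\lesssim e^{C\Theta}\tau^{-7/4}.
\end{equation}
The first assertion will follow once $\Theta(M)$ is bounded.

\medskip\noindent
(i) \emph{Early times.} As long as $\Theta\le1$, we have $\|w_X\|_\infty\lesssim\tau^{-15/4}$ by (\ref{sob}) and (\ref{boot}), and hence $\Theta\le C\tau^{-11/4}$. Choose $T_*\le M$, independent of $\delta$, such that this last bound is at most $1/2$ for $T\le T_*$. By continuity, $\Theta(T_*)\le1/2$. In particular $w(T_*)$ is bounded in $H^2$.

\medskip\noindent
(ii) \emph{Passage through the catastrophe.} On $[T_*,M]$ the weight $\tau$ is bounded, and $\|w\|\lesssim1$ by (\ref{boot}). With $y=\|w_{XX}\|$, interpolation gives $\|w\|_\infty\lesssim y^{1/4}$ and $\|w_X\|\lesssim y^{1/2}$. Consider
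\[
I[w]=\int\left(\tfrac1{480}w_{XX}^2-\tfrac1{24}ww_X^2+\tfrac1{24}w^4\right)dX=\frac{y^2}{480}+\bigO(1+y^{5/4}).
\]
This is the classical $H^2$ conservation law of (\ref{KdVU}) \cite{KMGZ}, and its variational derivative is $G[w]$. The KdV terms in (\ref{w}) therefore do not contribute to $dI/dT$. Moreover $G[w]w_X=Q_X$, where
\[
Q=\tfrac1{24}(w^4+ww_X^2)+\tfrac1{480}(2w_Xw_{XXX}-w_{XX}^2).
\]
Hence
\[
\frac{dI}{dT}=-\int G[w]\big((bw)_X+\rho\big)dX=\int b_X\big(Q-wG[w]\big)dX-\int\rho\,G[w]\,dX.
\]
Only derivatives of $b$ appear, and they are bounded. Integrate by parts until at most two derivatives fall on each factor $w$. The quadratic and linear terms are then $\bigO(1+y^2)$, and the cubic and quartic terms are $\bigO(1+y^{5/4})$. Thus $|dI/dT|\lesssim I+C$. By Gronwall's inequality $I$ is bounded on $[T_*,M]$, and so are $y$, $\|w_X\|_\infty$ and $\Theta$. This proves the first assertion. By (\ref{sob}) it implies
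\begin{equation}\label{wsup}
|\p^jw|\lesssim\tau^{-j-11/4},\qquad j\ge0,
\end{equation}
so that adding a fixed multiple of $w$ to $a$ preserves (\ref{a}).

\medskip\noindent
(iii) \emph{The weighted bound.} Put $m=b^2$. By (\ref{w}), $z=mw$ vanishes at $T_\delta$ and solves (\ref{lin}) with $\mu=0$, $a=b+\frac12w$ and
\[
F=-m\rho+(m_T+bm_X)w+\tfrac12m_Xw^2+\tfrac1{12}(m_{XXX}w+3m_{XX}w_X+3m_Xw_{XX}).
\]
The coefficient $m_T+bm_X=2b(b_T+bb_X)$ is supported in $R\le2L$, where all its derivatives are bounded. By (\ref{b1}) and (\ref{wsup}), multiplication by $w$ or by a derivative of $m$ is bounded in $\|\cdot\|_n$. So (\ref{b2}) and the first assertion give $\|F\|_n\lesssim\tau^{-7/4}$, and Lemma \ref{lem:energy} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Construction of $U$}
Since $M$ is arbitrary, Lemma \ref{lem:hopf}, (\ref{wsup}) and (\ref{KdVU}) show that all derivatives of $V^\delta$ are bounded on compact subsets of $\mathbb R^2$ as $\delta\to0$. Along some sequence $\delta\to0$, the functions $V^\delta$ therefore converge locally, with all derivatives, to a real smooth solution $U$ of (\ref{KdVU}) on $\mathbb R^2$.

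Fix $M$ again and put $w^0=U-b^0$. It solves the differential equation in (\ref{w}) with $\delta=0$. By (\ref{b3}) and Fatou's lemma, it satisfies the bounds of Proposition \ref{prop:w} and (\ref{wsup}) for all $T\le M$. The cubic equation for $v^0$ implies $R^2\lesssim\tau+(b^0)^2$. Using Leibniz' rule and (\ref{b1}), we can thus combine the two bounds of Proposition \ref{prop:w} into
\begin{equation}\label{W}
\|R^2\p^jw^0\|\lesssim\tau^{-j-5/4},\qquad j\ge0.
\end{equation}

\subsection{The $P_I^2$ equation}
Let $S=X-TU+G[U]$ and $\mathcal L=\p_T+U\p+\frac1{12}\p^3$. Writing $U_j=\p^jU$, we find from (\ref{KdVU}) that $\mathcal L(X-TU)=0$ and
\begin{align*}
&\mathcal L\big(\tfrac16U^3\big)=\tfrac1{12}U_1^3+\tfrac14UU_1U_2,\qquad
\mathcal L\big(\tfrac1{240}U_4\big)=-\tfrac1{48}U_1U_4-\tfrac1{24}U_2U_3,\\
&\mathcal L\big(\tfrac1{24}(U_1^2+2UU_2)\big)=-\tfrac1{12}U_1^3-\tfrac14UU_1U_2+\tfrac1{48}U_1U_4+\tfrac1{24}U_2U_3.
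\end{align*}
Hence $\mathcal LS=0$. In other words, $z=S_X$ solves (\ref{lin}) with $a=U$, $\mu=0$ and $F=0$.

To estimate $S$, substitute $U=b^0+w^0$. This gives
\begin{equation}\label{S}
S=S_0+\big(\tfrac12(b^0)^2-T\big)w^0+\sum_{j=0}^4c_j\,\p^jw^0,\qquad S_0=X-Tb^0+G[b^0],
\end{equation}
where the coefficients $c_j$ and all their $X$-derivatives are $\bigO(R)$, by (\ref{near}) and (\ref{wsup}). For $R\ge2L$ the terms of $S_0$ without derivatives cancel by (\ref{cubic}), so that $S_0$ and its $X$-derivatives are $\bigO(R^{-4})$. From (\ref{Rint}) and (\ref{W}) we conclude that $\|\p^jS\|\lesssim\tau^{-5/4}$ for all $j\ge0$.

Since $a=U=b^0+w^0$ satisfies (\ref{a}), Lemma \ref{lem:energy} gives
\[
\|S_X(T)\|_0\lesssim\|S_X(T_1)\|_0\lesssim\tau(T_1)^{-3/4}\to0,\qquad\mbox{as $T_1\to-\infty$.}
\]
So $S_X=0$, and since $S\in L^2$ we have $S=0$. This is the $P_I^2$ equation (\ref{PI2}).

Now fix $T$ and let $X\to\pm\infty$. By (\ref{W}) and Sobolev's inequality on unit intervals, $\p^jw^0=\bigO(R^{-2})$. Then (\ref{S}) with $S=0$ shows that $(\frac12(b^0)^2-T)w^0=\bigO(R^{-1})$, and thus $w^0=\bigO(|X|^{-1})$. For large $|X|$, $b^0$ is the real root of $X=Tv-\frac16v^3$, which has the expansion (\ref{asym}). Therefore $U$ satisfies (\ref{asym}), and it is the solution named in Theorem \ref{main}.

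\subsection{The error term}
Let $\delta>0$ be any small number, and put $d=b^\delta-b^0$ and $z=w^\delta-w^0$. Subtracting the equations for $w^\delta$ and $w^0$, we see that $z$ solves (\ref{lin}) with
\[
\mu=0,\qquad a=b^\delta+\tfrac12(w^\delta+w^0),\qquad F=-(\rho^\delta-\rho^0)-(dw^0)_X.
\]
This coefficient $a$ satisfies (\ref{a}). By (\ref{b3}) and (\ref{W}) we have $\|dw^0\|_2\lesssim\delta\tau^{-3/4}$, so that (\ref{sob}) and (\ref{b3}) give $\|F\|_1\lesssim\delta\tau^{-7/4}$. At the initial time, $\|z(T_\delta)\|_1=\|w^0(T_\delta)\|_1\lesssim\delta^{7/2}$. Lemma \ref{lem:energy} yields $\|z\|_\infty\le\|z\|_1\lesssim\delta$. Consequently
\[
|V^\delta-U|\le|d|+|z|\lesssim\delta R^2,\qquad X\in\mathbb R,\quad T_\delta\le T\le M.
\]
Since $u=u_c+\delta V^\delta$ and $\delta^2=\bigO(\e^{4/7})$, this proves Theorem \ref{main} when $\xi_c$ is the only minimum point of $u_0'$.\hfill$\Box$

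\section{Simultaneous catastrophes}\label{sec:several}

The statement in \cite{CG} refers to a single point of gradient catastrophe, but does not formally exclude further, possibly degenerate, ones at the same time $t_c$. We show here that they have no effect on (\ref{expansion}).

Choose $\tilde u_0\in H^\infty$ which equals $u_0$ near $\xi_c$ and whose derivative is minimal only at $\xi_c$. For instance, multiply $u_c+\int_{\xi_c}^x\varphi u_0'\,d\xi$ by a very wide cut-off, where $0\le\varphi\le1$ has small support and equals $1$ near $\xi_c$. Let $\tilde u$ be the corresponding KdV solution. It satisfies (\ref{expansion}), so it is enough to estimate $z=u-\tilde u$ near $x_c$. We return to the variables $x,t$ and consider times $0\le t\le t_2:=t_c+kM\delta^2/6$. Note that $t_2\le t_c+\e^{1/2}$ for small $\e$. By (\ref{b1}) and (\ref{wsup}), $\tilde u$ is uniformly bounded, and $\gamma(t)=\sup_x(-6\tilde u_x)$ satisfies
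\begin{equation}\label{gamma}
\exp\int_0^{t_2}\gamma\,dt\lesssim\tau(T_\delta)\lesssim\e^{-4/7}.
\end{equation}

\noindent
(i) \emph{A rough Hopf approximation.} Put $s=\max\{t_c-t,\e^{1/2}\}$, and let $h(\cdot,t)$ be the solution of (\ref{hopf}) at time $t_c-s$. Since $J\ge s/t_c$ and $\p_x=J^{-1}\p_\xi$, we have $-6h_x\le1/s$ and $\|\p_x^jh\|\lesssim s^{3/2-2j}$ for $j\ge1$. The residual of $h$ in (\ref{KdV}) is thus $\bigO(\e^2s^{-9/2})$ in $L^2$. This includes the term $6hh_x$ which is present when $s=\e^{1/2}$. The $L^2$ energy identity gives $\frac d{dt}\|u-h\|\le\frac1{2s}\|u-h\|+C\e^2s^{-9/2}$, and hence
\begin{equation}\label{rough}
\|u-h\|\lesssim\e^2s^{-7/2}.
\end{equation}
The same holds for $\tilde u$ and its Hopf approximation $\tilde h$.

\medskip\noindent
(ii) \emph{Bounds on derivatives.} Put $D=\e\p_x$ and $A(t)=1+\|u(t)\|_\infty$. For each $n\ge1$, equation (\ref{KdV}) conserves an integral $\int((D^nu)^2+P_n)\,dx$ \cite{KMGZ}. Here $P_n$ is a combination, with coefficients independent of $\e$, of monomials $D^{j_1}u\cdots D^{j_p}u$ with $p\ge3$, $\sum j_i=2l$ and $j_i\le l$, where $l=n+2-p$. By the H\"older and Gagliardo-Nirenberg inequalities and the conservation of $\|u\|$, the integral of such a monomial is at most
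\[
CA^{n-l}\|D^lu\|^2\lesssim A^{n-l}\|D^nu\|^{2l/n}.
\]
Young's inequality then gives $\|D^nu\|\lesssim A^{n/2}$, and likewise $\|D^n\tilde u\|\lesssim1$. In particular
\[
A\lesssim1+\|u-h\|^{3/4}\|\p_x^2(u-h)\|^{1/4}\lesssim1+\|u-h\|^{3/4}\e^{-1/2}A^{1/4}.
\]
By (\ref{rough}) it follows that $A\lesssim1+\e^{4/3}s^{-7/2}$. With $t_1=t_c-\e^{1/12}$, we obtain
\begin{equation}\label{A}
A\lesssim\e^{-5/12},\qquad\int_{t_1}^{t_2}A\,dt\lesssim\e^{1/12}.
\end{equation}

\noindent
(iii) \emph{Localization.} Let $\chi(x)={\rm sech}(\e^{-1/24}(x-x_c))$ and $E=\|\chi z\|^2+\e^4$. At time $t_1$ the functions $h$ and $\tilde h$ agree on a fixed neighborhood of $x_c$, so that $E(t_1)\lesssim\e^{4-7/12}$ by (\ref{rough}). The equation $z_t+6(\tilde uz)_x+6zz_x+\e^2z_{xxx}=0$ gives the weighted identity, in the manner of Kato \cite{Kato},
\[
\frac{dE}{dt}=\int\Big(-6\tilde u_x\chi^2+(6\tilde u+4z)(\chi^2)_x+\e^2(\chi^2)_{xxx}\Big)z^2dx-3\int(\chi^2)_x(Dz)^2dx.
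\]
Since $|\p_x^j\chi|\lesssim\e^{-j/24}\chi$, the right hand side is at most $\gamma E+C\e^{-1/24}(AE+\|D(\chi z)\|^2)$. Interpolating with $n=96$, and using (ii) and $E\ge\e^4$, we find
\[
\|D(\chi z)\|^2\le\|\chi z\|^{2-2/n}\|D^n(\chi z)\|^{2/n}\lesssim AE^{1-1/n}\le\e^{-1/24}AE.
\]
Thus $dE/dt\le(\gamma+C\e^{-1/12}A)E$. By (\ref{gamma}) and (\ref{A}), $E\lesssim\e^{4-7/12-4/7}\le\e^{14/5}$ on $[t_1,t_2]$. On this interval, therefore,
\[
\|\chi z\|_\infty^2\le\e^{-1}\|\chi z\|\,\|D(\chi z)\|\lesssim\e^{-1-1/48-5/24}E\lesssim\e^{3/2}.
\]
When $X$ and $T$ are bounded, we have $t\ge t_1$ and $\chi(x)\ge1/2$ for small $\e$. Hence $u-\tilde u=\bigO(\e^{3/4})$ there, and Theorem \ref{main} holds in all cases.\hfill$\Box$

\end{document}
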